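\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\tM}{\widetilde M}
\newcommand{\tN}{\widetilde N}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title[Non--homotopic symplectic structures and circle actions]{Non--homotopic symplectic structures on $4$--manifolds with a circle action}
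\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed $4$--manifold with a free circle action every class in the symplectic cone has infinitely many symplectic representatives, no two of which are joined by a path of symplectic forms. The cohomology class is allowed to vary along the path. Every such class also has representatives which are not homotopic to any invariant form. The first statement extends to all circle actions without fixed points. Infinite families were known before on ruled surfaces and, for paths of constant class, on the $4$--torus.
\end{abstract}

\maketitle

\section{Introduction and main results}

Suppose that the circle acts freely on a closed $4$--manifold $M$. We write $p:M\to N$ for the resulting principal bundle and $p_*:H^2(M;\R)\to H^1(N;\R)$ for integration over its fibers. Two symplectic forms on $M$ are \emph{homotopic} if they are joined by a path of symplectic forms, and \emph{isotopic} if the path can be chosen within one cohomology class. We will prove the following theorem.

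\begin{theorem}\label{thm:main}
Let $M$ be a closed, oriented $4$--manifold with a free circle action. Suppose that $\psi\in H^2(M;\R)$ has positive square and that $p_*(\psi)$ is the class of a nowhere vanishing closed $1$--form. Then $\psi$ is represented by symplectic forms $\w_0,\w_1,\w_2,\dots$ such that
\begin{enumerate}
\item $\w_0$ is $S^1$--invariant, and each $\w_i$ is the pullback of $\w_0$ by a diffeomorphism,
\item no two of the $\w_i$ are homotopic,
\item for $i\geq 1$ the form $\w_i$ is not homotopic to any $S^1$--invariant symplectic form.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The existence of $\w_0$, under the same hypotheses, is the main theorem of Friedl and Vidussi \cite[Theorem~1.1]{FV12}, which builds on \cite{FGM91}. By \cite{FV13} the hypotheses on $\psi$ hold for every symplectic form compatible with the orientation, so Theorem \ref{thm:main} covers the whole symplectic cone. Hajduk and Walczak \cite{HW06} showed that cohomologous invariant forms are isotopic.
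\item The remark following \cite[Theorem~1.2]{FV12} leaves open whether every symplectic form on $S^1\times N$ is isotopic, or at least homotopic, to an invariant one. By Theorem \ref{thm:main} both statements fail for every fibered $N$ and in every symplectic class.
\item Wang \cite{Wan26} used the diffeomorphisms of Budney--Gabai \cite{BG19} and Watanabe \cite{Wat20} to find non--isotopic symplectic forms on $S^1\times D^3$. The first closed examples in dimension four are the irrational ruled surfaces of Lin--Wu \cite{LW25}, see also Lin--Wu--Xie--Zhang \cite{LWXZ25}. Their work settles the case $M=S^2\times T^2$ of Theorem \ref{thm:main}, and we quote it for that case. All other $M$ in the theorem are aspherical.
\item Lou and Zhang \cite{LZ26} recently found infinitely many \emph{non--isotopic} forms in each symplectic class of $T^4$, and two in each symplectic class of a bielliptic surface. Their proof relies on the translations of $T^4$ and on the cohomology class being constant. It also gives injectivity results for the homotopy groups of $\operatorname{Diff}_\partial(S^1\times D^3)$ and $\operatorname{Diff}_\partial(D^4)$, which we do not recover. Since Theorem \ref{thm:main} excludes homotopies, it is, as far as we know, new for $T^4$ as well.
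\end{enumerate}
\end{remark}

In the aspherical case one group of diffeomorphisms works for all manifolds and all forms, and the action need not be free. Let $X=S^1\times\R^3$ and let $\DD$ be the group of compactly supported diffeomorphisms of $X$. A \emph{tube} in $M$ is an $S^1$--equivariant, orientation preserving embedding $X\to M$. Once a tube is chosen, $\DD$ acts on $M$.

\begin{theorem}\label{thm:group}
There is a free abelian subgroup $\GG\subset\DD$ of infinite rank with the following property. Let $M$ be a closed, oriented, aspherical $4$--manifold with an effective circle action, and choose a tube in $M$. Then for all invariant symplectic forms $\w,\w'$ on $M$ and all $f,g\in\GG$:
\begin{enumerate}
\item $f^*\w$ is cohomologous to $\w$, and is joined to $\w$ by a path of non--degenerate $2$--forms,
\item if $f^*\w$ and $g^*\w'$ are homotopic, then $f=g$.
\end{enumerate}
\end{theorem}

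This applies for instance to $T^4$, to the Kodaira--Thurston manifolds, to all bielliptic surfaces, and to $S^1\times N$ for every aspherical fibered $3$--manifold $N$. We prove Theorem \ref{thm:group} in Section \ref{sec:const}. In Section \ref{sec:cone} we deduce from it Theorem \ref{thm:main} and the next result, in which the equivalence of (1) and (2) is due to Friedl--Vidussi \cite{FV13} and Bowden \cite{Bow14}.

\begin{theorem}\label{thm:cone}
Let $M$ be a closed $4$--manifold with a fixed point free circle action. For $\psi\in H^2(M;\R)$ the following are equivalent:
\begin{enumerate}
\item $\psi$ contains a symplectic form,
\item $\psi$ contains an $S^1$--invariant symplectic form,
\item $\psi$ contains infinitely many pairwise non--homotopic symplectic forms.
\end{enumerate}
\end{theorem}

\noindent\textbf{Convention.} Maps and families of maps are smooth, $M$ is connected, and cohomology has real coefficients. We put $S^1=\R/\Z$ and $I=[0,1]$. The action is written $(x,\tau)\mapsto x+\tau$ and its generator is $\partial_t$. A form and its pullback under a projection or a covering are denoted by the same letter. In $\R^4=\R\times\R^3$ the real number $\tau$ stands for the vector $(\tau,0)$.

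\section{Construction of non--homotopic symplectic forms}\label{sec:const}

\subsection{Outline of the proof of Theorem \ref{thm:group}}

The idea is to study the images of all the orbits under a diffeomorphism $f$ as one family of knots. For suitable $f$ this family is knotted. If on the other hand $f^*\w$ is homotopic to an invariant form, then holomorphic cylinders in a covering space of $M$ unknot it. We state three lemmas which make this precise and derive the theorem from them. They are proved in Sections \ref{sec:knotted}, \ref{sec:moser} and \ref{sec:curves}.

In these lemmas and their proofs we assume that the action is free and that $N$ fibers over $S^1$ with fiber of positive genus. Thus $\pi=\pi_1(N)$ is torsion--free and the universal cover $\tN$ is diffeomorphic to $\R^3$. Let $p:E\to\tN$ be the pullback of $M\to N$, so that $M=E/\pi$. The circle action lifts to a free $\R$--action on the universal cover $\tM$ which commutes with $\pi_1(M)$, and $E=\tM/\Z$.

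A \emph{circle field} is a map $\gamma:M\times S^1\to M$ such that each loop $\gamma_x=\gamma(x,\cdot)$ is freely homotopic to an orbit and lifts to an injective loop in $E$. It is \emph{trivial} if it is homotopic, through circle fields, to one of the form $(x,\tau)\mapsto q(x)+\tau$ with $q:M\to M$. A diffeomorphism $f$ of $M$ which is homotopic to the identity defines the circle field
\[ \gamma^f(x,\tau)=f(x+\tau).\]
Every element of $\DD$ is homotopic to the identity with compact support, by a linear homotopy.

\begin{lemma}\label{lem:knotted}
There is a free abelian subgroup $\FF\subset\DD$ of infinite rank, independent of $M$, with the following property. Let $1\neq f\in\FF$, and let $f_M$ be the diffeomorphism of $M$ which equals $f$ in each of $m\geq1$ disjoint tubes and is the identity elsewhere. Then $\gamma^{f_M}$ is not trivial.
\end{lemma}

Now let $\w$ be an invariant symplectic form. Then $\alpha=-\iota_{\partial_t}\w$ is a nowhere vanishing closed $1$--form on $N$. We choose a primitive $a$ of $\alpha$ on $\tN$. The level sets of $a$ in $\tN$ are planes, and $\w$ induces an area form on each of them. For a second invariant form $\w'$ we use the notation $\alpha',a'$.

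A \emph{controlled family} is a family of symplectomorphisms
\[ \Psi_b:(E,\w')\to(E,\w),\qquad b\in\tN,\]
each homotopic to the identity, such that $\Psi_{gb}=g\Psi_bg^{-1}$ for $g\in\pi$ and such that the following holds for some $R>0$:
\begin{itemize}
\item[$(*)$] Every $b\in\tN$ has a connected open neighborhood $U_b$ in the plane $\{a'=a'(b)\}$, of $\w'$--area greater than $2R+2$, such that $|a\circ\Psi_b-a(b)|<R$ on $p^{-1}(U_b)$.
\end{itemize}
The map $(x,\tau)\mapsto\Psi_{p(x)}(x+\tau)$ then descends from $E$ to a circle field $\gamma^\Psi$ on $M$.

\begin{lemma}\label{lem:moser}
Let $\w,\w'$ be invariant symplectic forms with rational classes, and let $f$ be a diffeomorphism of $M$ which is homotopic to the identity. Suppose that $f^*\w$ is homotopic to $\w'$. Then, after multiplying $\w'$ by a positive rational number, there is a controlled family $\Psi$ such that the circle fields $\gamma^\Psi$ and $\gamma^f$ are homotopic.
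\end{lemma}

\begin{lemma}\label{lem:curves}
Let $\w,\w'$ be invariant symplectic forms with rational classes. Then $\gamma^\Psi$ is trivial for every controlled family $\Psi$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:group}]
The derivative of $f\in\DD$ is a compactly supported map $X\to GL_4(\R)$. The one--point compactification of $X$ is homotopy equivalent to $S^3\vee S^4$, so the homotopy classes of such maps form a finitely generated abelian group. By the chain rule we get a homomorphism from $\FF$ to this group. Its kernel $\GG$ is free abelian of infinite rank. For $f\in\GG$ the bundle map $df:TX\to TX$ is homotopic to the identity through fiberwise isomorphisms, with compact support. This proves (1).

For (2) we pull back by $g^{-1}$ and so assume that $g=1$. An effective circle action on a closed aspherical manifold has no fixed points \cite{CR70}. A closed symplectic $4$--manifold with an effective, fixed point free circle action has a finite cover to which the action lifts as a free action. This is a result of Chen, see \cite[Section~2]{Bow14}. The given tube lifts to finitely many disjoint tubes. We rename the cover $M$, so that $f_M^*\w$ is homotopic to $\w'$. Adding small invariant closed forms, we may assume that $\w$ and $\w'$ have rational classes.

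Now $\alpha$ defines a fibration of $N$ over $S^1$. By the Gysin sequence the Euler class $e$ of $M\to N$ satisfies $e\cup[\alpha]=0$. If the fiber were a sphere, we would get $M=S^2\times T^2$, which is not aspherical. So the three lemmas apply. By Lemmas \ref{lem:moser} and \ref{lem:curves} the circle field $\gamma^{f_M}$ is trivial, and Lemma \ref{lem:knotted} gives $f=1$.
\end{proof}

\subsection{Linking numbers of circle fields}\label{sec:theta}

The invariants defined here are variants of the theta invariant of Watanabe \cite{Wat20} and of the configuration space invariants of Budney--Gabai \cite{BG19,BG23}. We need a version which makes sense for circle fields.

Fix an integer $j\geq3$ and put $(k_1,k_2,k_3)=(0,1,j)$. Let $C_1,C_2,C_3\subset\R^4$ be narrow open round cones about the negative first axis, the positive second axis and the positive first axis. The sets $k_i+\overline{C_i}$ are pairwise disjoint. Let $\nu_i$ be a closed $3$--form on $\R^4\sm\{k_i\}$ obtained, by radial projection from $k_i$, from a form of integral $1$ supported in $C_i\cap S^3$. Then $\nu_i\wedge\nu_l=0$ for $i\neq l$.

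There is a family of orientation preserving diffeomorphisms $\Phi_y:\tM\to\R^4$, $y\in\tM$, with
\begin{equation}\label{eq:charts}
\Phi_y(y)=0,\qquad \Phi_y(z+\tau)=\Phi_y(z)+\tau,\qquad \Phi_{gy}(gz)=\Phi_y(z)\quad\text{for } g\in\pi_1(M).
\end{equation}
Indeed, $\tN\times_\pi\tN\to N$ is a smooth $\R^3$--bundle with a diagonal section. As $\operatorname{Diff}(\R^3,0)\simeq GL_3(\R)$, it is isomorphic to its linearization $TN$, which is trivial. This provides the last three coordinates of $\Phi_y$. For the first one we take $\sum_g\chi(gy)(t(gz)-t(gy))$, where $t:\tM\to\R$ is $\R$--equivariant and $\chi$ is a compactly supported function whose $\pi_1(M)$--translates add up to $1$.

Given a circle field $\gamma$, lift each $\gamma_x$ to $\tilde\gamma_x:\R\to\tM$. This lift is injective and satisfies $\tilde\gamma_x(\tau+1)=\tilde\gamma_x(\tau)+1$. The map
\[ G:M\times\R\to\R^4,\qquad G(x,\tau)=\Phi_{\tilde\gamma_x(0)}(\tilde\gamma_x(\tau)),\]
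does not depend on the lifts. It is injective in $\tau$, we have $G(x,k)=k$ for $k\in\Z$, and $G(x,\tau)-\tau$ is bounded. Hence $G^*\nu_1$ and $G^*\nu_2$ are smooth, compactly supported forms on $M\times(j,\infty)$. When both have compactly supported primitives, we choose such a primitive $\kappa$ of $G^*\nu_1$ and set
\[ \theta_j(\gamma)=\int_{M\times(j,\infty)}\kappa\wedge G^*\nu_2.\]
Up to sign this is the linking number of the preimages of two rays which start at $0$ and $1$. It is independent of $\kappa$ because $G^*\nu_2$ is exact. Primitives extend over homotopies of circle fields, so Stokes' theorem and $\nu_1\wedge\nu_2=0$ show that $\theta_j$ is a homotopy invariant. If all $\gamma_x$ are orbits, then $G(x,\tau)=\tau$. So $\theta_j$ vanishes on trivial circle fields.

For $f\in\DD$ let $\tilde f:\R^4\to\R^4$ be the lift which is the identity far from the first axis. We define $\theta_j(f)$ by the same formula, using
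\[ G_f:X\times(j,\infty)\to\R^4,\qquad G_f(x,\tau)=\tilde f(x+\tau)-\tilde f(x).\]
The primitives exist since $H^3_c(X\times(j,\infty))=0$, and $\theta_j(f)$ is an isotopy invariant. For $f_M$ as in Lemma \ref{lem:knotted} we have
\begin{equation}\label{eq:local}
\theta_j(\gamma^{f_M})=m\,\theta_j(f).
\end{equation}
To see this, conjugate $f$ by a dilation so that it is supported in $S^1\times B$ for a very small ball $B$. For $y,z\in\R\times B$ the last three coordinates of $\Phi_y(z)$ are $C^1$--close to $A(p(z)-p(y))$ for a fixed $A\in GL_3^+(\R)$. So linear interpolation, followed by a path from $A$ to $1$, deforms $\Phi_y$ on $\R\times B$ to $z\mapsto z-y$ through injective $\R$--equivariant maps sending $y$ to $0$. This deforms $G$ to the map which is $G_f$ over each tube and is $(x,\tau)\mapsto\tau$ elsewhere, and \eqref{eq:local} follows.

\subsection{Triple products}\label{sec:triple}

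We will compute $\theta_j(f)$ as an integral of a product of three forms. Let $Z$ be an oriented manifold with a map $v:Z\to\R^4$ and three disjoint closed subsets $A_1,A_2,A_3$. A form on $Z\sm A_i$ is \emph{of type $i$} if
\begin{enumerate}
\item it vanishes near $A_l$ for $l\neq i$, and
\item outside a compact subset of $Z$ its support lies in $v^{-1}(k_i+C)$, for some closed cone $C\subset C_i\cup\{0\}$.
\end{enumerate}
If $v$ is proper, then (2) is not affected by bounded changes of $v$. A \emph{system} for $(A_i)$ is a triple $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ in which $\lambda_i$ is closed and of type $i$. The product $\lambda_2\wedge\lambda_3$ extends by zero to a closed form with compact support in $Z\sm A_1$, and similarly for the other pairs. So if $\partial Z=\emptyset$, then
\begin{equation}\label{eq:classes}
\int_Z\lambda_1\wedge\lambda_2\wedge\lambda_3\quad\text{depends only on the classes }[\lambda_i]\in H^*(Z\sm A_i).
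\end{equation}
A \emph{concordance} between two systems is a system on $Z\times I$ for $(A_i\times I)$ which is pulled back from the given ones near the two ends. Its \emph{weight} is the integral of its triple product. Weights add under concatenation and change sign under reversal.

Consider $P=(\R^4\times\R^4)/\Z$, with $\Z$ acting diagonally. We put $v(x,y)=y-x$ and $\Delta_i=v^{-1}(k_i)$. The pullbacks of the $\nu_i$ under $v$ form a system $\nu$ for $(\Delta_i)$. For $f\in\DD$ the diffeomorphisms $\tilde f\times1$ and $1\times\tilde f$ of $P$ change $v$ by a bounded amount, and $v$ is proper on their supports. Hence they preserve condition (2). Their composite $F=\tilde f\times\tilde f$ also preserves each $\Delta_i$.

\begin{lemma}\label{lem:weight}
The weight of any concordance from $\nu$ to $F^*\nu$ is $\pm\theta_j(f)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be such a concordance and let $W=v^{-1}((j,\infty))=X\times(j,\infty)$. The closed form $\lambda_1\wedge\lambda_2$ has compact support in $(P\sm\Delta_3)\times(0,1)$. In this manifold $[\lambda_3]=[\nu_3]$ is Poincar\'e dual to $W\times(0,1)$. So the weight is $\pm\int_{W\times I}\lambda_1\wedge\lambda_2$. On $W\times I$ the forms $\lambda_1,\lambda_2$ have compact support. They vanish on $W\times0$ and restrict to $G_f^*\nu_1,G_f^*\nu_2$ on $W\times1$. Thus $\lambda_1$ has a compactly supported primitive on $W\times I$, and the lemma follows from Stokes' theorem.
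\end{proof}

\subsection{Proof of Lemma \ref{lem:knotted}}\label{sec:knotted}

We use products of two barbell diffeomorphisms of Budney--Gabai \cite{BG19}, modeled on the theta graph surgeries of Watanabe \cite{Wat20} (compare \cite{Kos24}). The calculation adapts the cut--and--paste method of Kuperberg--Thurston \cite{KT99}, which Watanabe carried over to dimension four.

Fix $n\geq3$. Take disjoint flat round $3$--balls $D_1,D_2\subset(0,1)\times\R^3$ with boundaries $S_1,S_2$, and join $S_1$ to $S_2$ by two disjoint arcs. The interior of the first arc meets no integer translate of $D_1$ or $D_2$. The interior of the second arc meets these translates in exactly four points. It crosses $D_1+1$ and $D_2+n$ positively, and then $D_1+1$ and $D_2+n$ negatively, in this order. By general position the integer translates of the resulting $2$--complex are disjoint. Let
\[ V=T_1\cup T_2\cup H\cup H'\]
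be a thin regular neighborhood of the complex. Here $T_r=S_r\times D^2$, and $H,H'$ are $1$--handles along the two arcs. Then $V$ embeds in $X$. Let $S_0\subset V$ be a circle which runs once over each handle. The cycles $S_0,S_1,S_2$ form a basis of the reduced homology of $V$, and
\begin{equation}\label{eq:lk}
\lk(S_0+k,S_r+k')=0\qquad\text{for } r=1,2\text{ and integers }k\neq k'.
\end{equation}
We choose closed forms $\eps_0,\eps_1,\eps_2$ on $V$ representing the dual basis. The $1$--form $\eps_0$ is supported in the middle of $H'$. For $r=1,2$ the form $\eps_r$ is supported in $T_r$, where it is pulled back from a bump form on $S_r$ supported away from the handles.

\begin{claim}\label{cl:diffeo}
There are a diffeomorphism $f$ of $V$, equal to the identity near $\partial V$, and closed forms $\hat\eps_r$ on $V\times I$, equal to $\eps_r$ near $V\times0\cup\partial V\times I$ and to $f^*\eps_r$ near $V\times1$, such that $\int_{V\times I}\hat\eps_0\wedge\hat\eps_1\wedge\hat\eps_2=\pm1$.
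\end{claim}

\begin{proof}
Both $\BB=T_1\cup T_2\cup H$ and $\BB'=T_1\cup T_2\cup H'$ are boundary connected sums of two copies of $S^2\times D^2$. Let $\mu_r$ be a Thom form of $S_r$, supported in the interior of $T_r$, with $\int\eps_r\wedge\mu_r=1$. The barbell diffeomorphism $\varphi$ is supported in the interior of $\BB$. It changes a normal disc of $S_1$ by adding a copy of $S_2$, and a normal disc of $S_2$ by adding a copy of $-S_1$. See \cite[Construction~5.3]{BG19} and \cite[Section~2]{Liu26}. So, after replacing $\varphi$ by its inverse if necessary, the forms
\[ \varphi^*\eps_1-(\eps_1+\mu_2)\quad\text{and}\quad\varphi^*\eps_2-(\eps_2-\mu_1)\]
have primitives supported in the interior of $\BB$. Let $\varphi'$ be a diffeomorphism with the same properties for $\BB'$. Choose a function $\rho$ on $V$, equal to $\pm1$ on $T_1$ and to $0$ on $T_2$, such that $\eps_0'=\eps_0+d\rho$ is supported in the middle of $H$.

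A closed form $\eps$ is joined to $\eps+d\kappa$ by the closed form $\eps+d(\chi(s)\kappa)$ on $V\times I$, where $\chi$ is $0$ near $s=0$ and $1$ near $s=1$. In this way we perform the four moves
\begin{align*}
\varphi^*(\eps_0,\eps_1,\eps_2)&\to(\eps_0,\eps_1+\mu_2,\eps_2-\mu_1)\to(\eps_0',\eps_1+\mu_2,\eps_2-\mu_1)\\
&\to\varphi'^*(\eps_0',\eps_1,\eps_2)\to\varphi'^*(\eps_0,\eps_1,\eps_2),
\end{align*}
and we integrate the triple product over each of them. The first and third moves contribute $0$, because $\eps_0$ vanishes on $\BB$ and $\eps_0'$ vanishes on $\BB'$. The fourth contributes $0$ because $\eps_1\wedge\eps_2=0$. The second contributes
\[ \pm\int_V\rho\,(\eps_1+\mu_2)\wedge(\eps_2-\mu_1)=\pm\int_{T_1}\eps_1\wedge\mu_1=\pm1.\]
Concatenate the moves. On a thin collar of $\partial V$ the $2$--forms remain equal to $\eps_1,\eps_2$, and the $1$--form is $\eps_0+d(\chi_0(s)\rho)$ with $\chi_0$ vanishing near both ends. We cut off $\chi_0\rho$ within this collar so that it vanishes near $\partial V$. The triple product does not change, since $\eps_1\wedge\eps_2=0$. Pulling back by $\varphi^{-1}$ proves the claim with $f=\varphi'\circ\varphi^{-1}$.
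\end{proof}

We denote by $f_n\in\DD$ the extension of this diffeomorphism by the identity.

\begin{claim}\label{cl:milnor}
Let $k,k',k''$ be distinct integers, $S'\in\{S_1+k',S_2+k'\}$ and $S''\in\{S_1+k'',S_2+k''\}$. Suppose that $\ell,\ell',\ell''$ form, in some order, a system on $\R^4$ for $V+k,V+k',V+k''$, and that their classes are given by the linking numbers with $S_0+k$, $S'$ and $S''$. Then $\int\ell\wedge\ell'\wedge\ell''$ is $\pm1$ if $\{S',S''\}=\{S_1+k+1,S_2+k+n\}$, and is $0$ otherwise.
\end{claim}

\begin{proof}
By \eqref{eq:classes} we may choose convenient forms $\ell',\ell''$. Let $\delta',\delta''$ be closed $1$--forms on $\R^4\sm S'$ and $\R^4\sm S''$ which are dual to the flat balls bounded by $S',S''$ and are supported very close to them. Their supports are disjoint. By \eqref{eq:lk} we have $\delta'=dg'$ near $(V+k)\cup(V+k'')$. Near $V+k''$ the support of $\delta''$ lies in a thickening of $S''$ on which $g'$ is constant, and we arrange this constant to be $0$. Choose $g''$ symmetrically. We replace $\delta',\delta''$ by $d(\chi g'),d(\chi g'')$ wherever $g',g''$ are defined. Here $\chi$ vanishes near the three translates of $V$ and equals $1$ outside a slightly larger neighborhood. The resulting forms have bounded support, and we take them as $\ell',\ell''$.

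Their product is supported near $V+k$. As $dg'\wedge dg''=0$, it equals $d\mu$ for the form
\[ \mu=\chi g'\,d(\chi g'')-g'\,dg'',\]
which is supported near $V+k$. Since $\ell$ is dual to a surface bounded by $S_0+k$, we obtain
\[ \int\ell\wedge\ell'\wedge\ell''=\pm\int_{S_0+k}\mu=\pm\int_{S_0+k}g'\,dg''.\]
In the first case of the claim, $(g',g'')$ maps $S_0+k$ once around the boundary of a unit square. In all other cases $g'$ or $g''$ is constant on $S_0+k$.
\end{proof}

\begin{claim}\label{cl:conc}
For $f=f_n$ there is a concordance from $\nu$ to $F^*\nu$ whose weight is $\pm1$ if $j=n$ and is $0$ if $j\neq n$.
\end{claim}

\begin{proof}
Let $B_i\subset P$ be the image of $V\times(V+k_i)$, and let $A_i=\Delta_i\cup B_i$. The sets $A_i$ are disjoint, and each of them is preserved by both $\tilde f\times1$ and $1\times\tilde f$.

\emph{Step 1.} Let $l\neq i$. By \eqref{eq:lk} and the K\"unneth formula, $\nu_i$ has a primitive near $B_l$. This primitive is closed near the diagonal $B_l\cap\Delta_l$. Restriction to the diagonal is onto in cohomology, so we can make the primitive vanish near $\Delta_l$. Cutting off, we get compactly supported forms $\kappa_i$, vanishing near $\Delta_1\cup\Delta_2\cup\Delta_3$, such that $\lambda_i=\nu_i-d\kappa_i$ vanishes near $A_l$ for $l\neq i$. The forms $\nu_i-d(\chi(s)\kappa_i)$ give a concordance $\mathfrak c_0$ for $(\Delta_i)$ from $\nu$ to $\lambda$. By restriction, $\lambda$ is also a system for $(A_i)$.

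\emph{Step 2.} We construct a concordance $\mathfrak c_1$ for $(A_i)$ from $\lambda$ to $(\tilde f\times1)^*\lambda$. The map $\tilde f\times1$ is supported in $V\times\R^4\subset P$, and $A_i$ meets this region in $V\times(V+k_i)$. On the de Rham complex of $V$ there is a continuous chain homotopy from the identity to the projection onto the span of $1,\eps_0,\eps_1,\eps_2$ given by integration over a point and over $S_0,S_1,S_2$. We apply it in the variable $x\in V$, which does not enlarge supports in $y\in\R^4$. This gives
\[ \lambda_i=\ell_i+\sum_{r=0}^2\eps_r\wedge\ell_{ir}+d\zeta_i\qquad\text{on }V\times(\R^4\sm(V+k_i)).\]
Here $\ell_i,\ell_{ir}$ are closed forms of type $i$ in the variable $y$, and $\zeta_i$ is of type $i$. Since $[\lambda_i]=[\nu_i]$, the class of $\ell_{ir}$ is, up to sign, the linking number with $S_r+k_i$. We define $\mathfrak c_1$ on $V\times I\times\R^4$ by
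\[ \ell_i+\sum_{r=0}^2\hat\eps_r\wedge\ell_{ir}+d\big((1-\chi(s))\zeta_i+\chi(s)(f\times1)^*\zeta_i\big),\]
and by $\lambda_i$ on the rest of $P\times I$.

Each term of this formula, and the primitive in the last term, descends to the product of $\R^4$ with the mapping torus of $f:V\to V$. We close up the mapping torus by attaching $V\times S^1$, and extend the forms by pullback from $V\times\R^4$. The new part contributes nothing to the integrals. By \eqref{eq:classes} we may now discard the exact terms. For degree reasons the weight of $\mathfrak c_1$ is therefore
\[ \sum\pm\int_{V\times I}\hat\eps_{r_1}\wedge\hat\eps_{r_2}\wedge\hat\eps_{r_3}\cdot\int_{\R^4}\ell_{1r_1}\wedge\ell_{2r_2}\wedge\ell_{3r_3},\]
where the sum runs over the triples in which exactly one $r_i$ is $0$. By Claim \ref{cl:milnor} all terms vanish unless $\{0,1,j\}$ is a translate of $\{0,1,n\}$, that is, unless $j=n$. In that case only $(r_1,r_2,r_3)=(0,1,2)$ contributes, and the weight is $\pm1$ by Claim \ref{cl:diffeo}.

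Exchanging the roles of $x$ and $y$ gives a concordance $\mathfrak c_2$ from $\lambda$ to $(1\times\tilde f)^*\lambda$. In the calculation $k_i$ is now replaced by $-k_i$. Since $j\geq3$, the set $\{0,-1,-j\}$ is not a translate of $\{0,1,n\}$. So $\mathfrak c_2$ has weight $0$.

\emph{Step 3.} Concatenate $\mathfrak c_0$, $\mathfrak c_1$, $(\tilde f\times1)^*\mathfrak c_2$ and the reverse of $F^*\mathfrak c_0$. The first and last weights cancel. We get forms $\hat\lambda_i$ which lead from $\nu_i$ to $F^*\nu_i$ and have the required weight. However, they are only defined on
\[ Z_i=(P\times I)\sm(\Delta_i\times I\cup B_i\times[s_1,s_2]),\qquad 0<s_1<s_2<1.\]
We have $H^5_c(A_i)=0$, because $\dim\Delta_i=4$ and $V$ has the homotopy type of a $2$--complex. Together with $H^2(P)=0$, Alexander duality gives $H^2(P\sm A_i)=0$. The form $\hat\lambda_i-\nu_i$ is exact on both parts $\{s<s_2\}$ and $\{s>s_1\}$ of $Z_i$, since these retract onto the two ends. By Mayer--Vietoris, $\hat\lambda_i=\nu_i+d\hat\kappa_i$ on $Z_i$. We cut off $\hat\kappa_i$ so that it vanishes near $B_i\times[s_1,s_2]$, changing it only in a small neighborhood where the other two forms are zero. This leaves the triple product unchanged and produces a concordance for $(\Delta_i)$.
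\end{proof}

We can now finish the proof of Lemma \ref{lem:knotted}. Place the domains $V$ for $n=3,4,\dots$ far apart in the $\R^3$--direction. Then the $f_n$ have disjoint supports and generate an abelian group $\FF$. Let $f=\prod f_n^{c_n}$. Concatenating pullbacks of the concordances of Claim \ref{cl:conc} and of their reverses, we get a concordance from $\nu$ to $F^*\nu$ of weight $\pm c_j$. By Lemma \ref{lem:weight} and \eqref{eq:local},
\[ \theta_j(f)=\pm c_j\qquad\text{and}\qquad\theta_j(\gamma^{f_M})=\pm m\,c_j\qquad\text{for all }j\geq3.\]
So the $f_n$ form a basis of $\FF$, and $\gamma^{f_M}$ is trivial only if $f=1$. \qed

\subsection{Proof of Lemma \ref{lem:moser}}\label{sec:moser}

Since $H^2(E)=0$, Moser's method applies formally on $E$ even when the cohomology class on $M$ varies. The difficulty is to obtain complete flows which satisfy $(*)$. To this end we vary the class only in special directions.

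A closed $2$--form on $M$ is \emph{elementary} if it equals $\alpha_0\wedge\beta$, where $\alpha_0$ is a nowhere vanishing closed $1$--form on $N$ and $\beta$ is an invariant $1$--form on $M$ with $\beta(\partial_t)$ constant. Such forms are supplied by the following observation from \cite{FGM91} and \cite[Lemma~2.1]{FV12}. Suppose that $[\alpha_0]$ is rational, so that $\alpha_0$ is a multiple of $dq$ for a fibration $q:N\to S^1$ with connected fibers. If $h\in H^2(N)$ and $h\cup[\alpha_0]=0$, then by the Wang sequence $h$ is represented by $\chi(q)dq\wedge\beta_0$, with $\chi$ a bump function and $\beta_0$ a closed $1$--form on a fiber. So $p^*h$ has an elementary representative. Put
\[ e^\perp=\{c\in H^1(N):c\cup e=0\}=p_*H^2(M).\]
If $[\alpha_0]\in e^\perp$ we may take $h=e$, and we find a connection form $\eta$ on $M$ for which $\alpha_0\wedge\eta$ is closed, hence elementary. Note that $e^\perp$ is a rational subspace which contains $[\alpha]$ and $[\alpha']$.

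Let $\xi=\alpha_0\wedge\beta$ be elementary. Then $d\beta$ is a form on $N$ and $\alpha_0\wedge d\beta=0$. So $d\beta=\alpha_0\wedge\beta'$ for a $1$--form $\beta'$ on $N$, and $\beta'$ is closed on the leaves of $\alpha_0$. If $\beta$ is closed we take $\beta'=0$. Write $\alpha_0=da_0$ on $\tN$, and fix a vector field on $N$ on which $\alpha_0$ equals $1$. Its flow identifies $\tN$ with the product of $\R$ and any level set of $a_0$. For $b\in\tN$ let $u_b:\tN\to\R$ be the function which vanishes on the flow line through $b$ and satisfies $du_b=\beta'$ on each level set of $a_0$. Then $\beta+u_b\alpha_0$ is closed, and so
\[ \Lambda_b=(a_0-a_0(b))(\beta+u_b\alpha_0)\]
is a primitive of $\xi$ on $E$. It satisfies $g^*\Lambda_{gb}=\Lambda_b$ for $g\in\pi$. We measure distances with metrics lifted from $M$ and $N$.

\begin{lemma}\label{lem:flow}
Let $\w_s=\w_0+s(\xi+d\zeta)$, $s\in I$, be symplectic forms on $M$, with $\xi$ elementary. There are isotopies $\phi_{b,s}$ of $E$, starting at the identity, with $\phi_{b,s}^*\w_s=\w_0$ and $\phi_{gb,s}=g\phi_{b,s}g^{-1}$. For some $C$ independent of $b,s,x$ they have the following properties.
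\begin{enumerate}
\item $|a_0(\phi_{b,s}(x))-a_0(b)|\leq C(1+|a_0(x)-a_0(b)|)$.
\item If $\beta$ is closed, then $\dist(p(\phi_{b,s}(x)),b)\leq C(1+\dist(p(x),b))$.
\item $\phi_{b,s}$ commutes with every $g\in\pi$ which preserves $a_0$ and $u_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $Y$ by $\iota_Y\w_s=-\Lambda_b-\zeta$. Then
\[ Y=(a_0-a_0(b))(Y_1+u_bY_2)+Y_3,\]
where the $Y_i$ are time--dependent vector fields lifted from $M$ and $\iota_{Y_2}\w_s=-\alpha_0$. The key point is that $\alpha_0(Y_2)=0$. Hence $|da_0(Y)|\leq C(1+|a_0-a_0(b)|)$, and by Gronwall's inequality (1) holds for as long as the trajectory exists.

In particular a trajectory stays in a slab $|a_0-a_0(b)|\leq T$. Let $z$ be the projection along flow lines from this slab to the level set through $b$, and let $r$ be the distance from $z$ to $b$ in the complete intrinsic metric of that level set. A flow on $N$ has bounded derivative for bounded time. So on the slab $r$ is Lipschitz and $|u_b|\leq C_Tr$. Along the trajectory we get $|\dot r|\leq C_T'(1+r)$, so the trajectory stays in a compact set. The same holds backwards in time. Thus $Y$ generates an isotopy, and Moser's calculation gives $\phi_{b,s}^*\w_s=\w_0$.

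If $\beta$ is closed, then $u_b=0$ and $Y$ grows at most linearly in the distance to $b$. This gives (2). Equivariance and (3) are clear from the formula for $\Lambda_b$.
\end{proof}

Now consider a path of symplectic forms from $\w'$ to $f^*\w$. Suppose that its cohomology class varies only within a translate of the span of the classes of elementary forms $\xi_1,\dots,\xi_l$. Subdivide the path finely, write each increment as a sum of small multiples of the $\xi_i$ and a small exact form, and add the summands one at a time. The new path is a finite chain of segments to which Lemma \ref{lem:flow} applies. Let $\phi_b$ be the composite of the resulting time one maps.

Lifting a homotopy from the identity to $f$ gives a lift $\hat f:E\to E$ which commutes with $\pi$ and moves points by a bounded distance. Put
\[ \Psi_b=\hat f\circ\phi_b.\]
This is an equivariant family of symplectomorphisms $(E,\w')\to(E,\w)$, and the isotopies of Lemma \ref{lem:flow} give a homotopy from $\gamma^f$ to $\gamma^\Psi$. It remains to choose the $\xi_i$ so that $(*)$ holds. We will use the following observation.

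\begin{claim}\label{cl:periodic}
If some $g\neq1$ in $\pi$ preserves $a$ and $a'$ and commutes with all $\Psi_b$, then $(*)$ holds.
\end{claim}

\begin{proof}
Given $b$, choose a relatively compact, connected open set $O\subset\{a'=a'(b)\}$ which contains $b$ and $gb$. Then $U_b=\bigcup_{i\in\Z}g^iO$ is connected. It has infinite area, since $g$ has infinite order. The function $a\circ\Psi_b-a(b)$ is $g$--invariant, hence bounded on $p^{-1}(U_b)$. For points near $b$ we move $U_b$ to the nearby level sets by a flow lifted from $N$, and the bound is locally uniform. By equivariance and the compactness of $N$, one $R$ works for all $b$.
\end{proof}

\emph{Case 1: $\dim e^\perp=1$.} Choose $\eta$ such that $\xi=\alpha'\wedge\eta$ is closed. By the Gysin sequence every class in $H^2(M)$ has the form $p^*h+c[\xi]$. Its product with $[\xi]$ is $\pm h\cup[\alpha']$, and its square is $2c$ times this product. So the product with $[\xi]$ does not vanish along our path. We rescale the path, keeping its endpoint $f^*\w$, so that this product is constant. The class then varies parallel to the hyperplane $[\xi]^\perp$, which is spanned by elementary forms with $\alpha_0=\alpha'$. We take these as the $\xi_i$. (We may take $[\xi]$ to be rational: we have $[\xi]^2=0$, so $[\xi]$ lies in the rational affine space of isotropic classes over $p_*[\xi]$, and changing $\eta$ realizes each point of that space. So $\w'$ is rescaled by a rational number.)

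By Lemma \ref{lem:flow}(1), the function $a'\circ\Psi_b-a'(b)$ is bounded on $\{a'=a'(b)\}$, uniformly in $b$. The class $[\alpha]$ is a multiple of $[\alpha']$, so $a$ differs from a multiple of $a'$ by a bounded function. Hence $(*)$ holds with $U_b$ the whole plane.

\emph{Case 2: $\dim e^\perp\geq2$, and the fiber of $N$ has genus at least $2$.} Perturbing $\alpha$, we find nowhere vanishing closed forms $\alpha_1,\alpha_2,\dots$ whose classes are a rational basis of $e^\perp$. The annihilators of $[\alpha_1]$ and $[\alpha_2]$ together span $H^2(N)$. So by the Gysin sequence $H^2(M)$ is spanned by elementary forms, and we take any finite spanning set.

Let $\pi'=[\pi,\pi]$. For every elementary form the group $\pi'$ preserves $a_0$, and $g\mapsto u_b\circ g-u_b$ is a homomorphism from $\pi'$ to the additive group of functions of $a_0$. Hence $[\pi',\pi']$ preserves $a_0$ and $u_b$. It also preserves $a$ and $a'$, and it is non--trivial because $\pi$ is not solvable. Now apply Lemma \ref{lem:flow}(3) and Claim \ref{cl:periodic}.

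\emph{Case 3: $\dim e^\perp=2$, and the fiber of $N$ is a torus.} Since $b_1(N)\geq2$, the monodromy is unipotent. So $N$ is a principal circle bundle over $T^2$, and we can choose this bundle such that $e^\perp$ is spanned by linear forms $\alpha_1,\alpha_2$ on $T^2$. The class $e$ annihilates both, so it is a multiple of $[\alpha_1\wedge\alpha_2]$. Thus $N\to T^2$ and $M\to N$ have connection forms $\eta_1$ and $\eta_2$ whose curvatures are constant multiples of $\alpha_1\wedge\alpha_2$. By the two Gysin sequences, $H^2(M)$ is spanned by the elementary forms $\alpha_1\wedge\alpha_2$ and $\alpha_i\wedge\eta_l$. For each of them we can take $\beta'$ to be a constant multiple of $\alpha_1$ or $\alpha_2$. The class $g\in\pi$ of the fiber of $N\to T^2$ is killed by $e^\perp$, so it preserves $a$, $a'$ and all the functions $a_0,u_b$. Again Lemma \ref{lem:flow}(3) and Claim \ref{cl:periodic} apply.

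\emph{Case 4: $\dim e^\perp=3$, and the fiber of $N$ is a torus.} Then $N=T^3$, $e=0$ and $M=T^4$. We take the six coordinate $2$--forms, which are elementary with closed $\beta$. Let $U_b$ be the intrinsic open ball of radius $r\geq1$ about $b$ in $\{a'=a'(b)\}$. These planes are the universal covers of a compact family of tori, so $U_b$ has area at least $cr^2$ with $c>0$ independent of $b$ and $r$. By Lemma \ref{lem:flow}(2) we have $|a\circ\Psi_b-a(b)|<Cr$ on $p^{-1}(U_b)$. So $(*)$ holds with $R=Cr$ for large $r$.

These cases are exhaustive, and Lemma \ref{lem:moser} is proved. \qed

\subsection{Proof of Lemma \ref{lem:curves}}\label{sec:curves}

The use of foliations by holomorphic spheres to produce smooth isotopies goes back to Gromov \cite{Gro85}, see also \cite{HI05,LW25}. We need the following form of his theorem, see \cite[Section~9.4]{MS12}. Give $S^2\times S^2$ a product symplectic form for which the area of the second factor is an integer multiple of the area of the first. Then for every compatible $J$, each point lies on a unique $J$--holomorphic sphere in the class $[S^2\times\mathrm{pt}]$. These spheres are embedded and regular, so they depend smoothly on the point and on $J$.

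\emph{Step 1: product coordinates.} Choose a connection form $\eta$ with $\alpha\wedge\eta$ closed. Then $\w=\Omega+\alpha\wedge\eta$, where $\Omega$ is a closed form on $N$ and $\Omega\wedge\alpha$ vanishes nowhere. The vector field in $\ker\Omega$ on which $\alpha$ equals $1$ identifies $\tN$ with $\R\times\Pi$, where the plane $\Pi$ is the space of its flow lines. The form $\Omega$ descends to an area form $\sigma$ on $\Pi$.

The connection $\eta$ is flat over each level set of $a$. For $x\in E$ put $a_x=a-a(x)$. Let $t_x:E\to S^1$ be the function which vanishes on the horizontal lift through $x$ of a flow line and satisfies $dt_x=\eta$ on each level set of $a$. We obtain identifications
\[ (E,\w)=(\R\times S^1\times\Pi,\ da_x\wedge dt_x+\sigma)\]
which depend smoothly and $\pi$--equivariantly on $x$. A metric on $N$, restricted to the level set through $p(x)$, gives an equivariant family of complex structures $\mathfrak j_x$ on $\Pi$. The same construction for $\w'$ gives $a'_x,t'_x,\Pi',\sigma'$ and $\mathfrak j'_x$. We write $\Psi_x$ for $\Psi_{p(x)}$ in these coordinates, and $(0,0,z_x)$ for the primed coordinates of $x$.

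\emph{Step 2: a trivial circle field.} Compactify $(-R-1,R+1)\times S^1$ to a sphere $S^2$ of area $A=2R+2$, with a rotation invariant complex structure. Consider equivariant families $J=(J_x)_{x\in E}$ of compatible almost complex structures on $S^2\times\Pi$. We require $J$ to agree with the product structure given by $\mathfrak j_x$ outside a subset of $E\times(-R-1,R+1)\times S^1\times\Pi$ which is compact modulo $\pi$. Any such family can be deformed, through such families, to the product family.

A large disc in $\Pi$ embeds symplectically in a sphere whose area is a multiple of $A$, so Gromov's theorem applies. The spheres $S^2\times\{z\}$ are holomorphic for $z$ outside a slightly smaller disc, and the other spheres avoid them. Hence there is a unique $J_x$--sphere $\Sigma_x\subset S^2\times\Pi$ in the class $[S^2\times\mathrm{pt}]$ through $\Psi_x(x)$. By positivity of intersections it meets each of the two planes $\{\text{pole}\}\times\Pi$ once, transversally. Removing these two points leaves a cylinder $\Sigma_x^\circ\subset E$ whose inclusion is an isomorphism on $\pi_1$. There is a unique biholomorphism
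\[ c_x:\CC/i\Z\to\Sigma_x^\circ\]
such that $c_x(0)=\Psi_x(x)$ and $\tau\mapsto c_x(i\tau)$ is homotopic to an orbit. The formula $\gamma^J(x,\tau)=c_x(i\tau)$ defines a circle field on $M$. For the product family it is $\Psi_x(x)+\tau$. So $\gamma^J$ is trivial for every $J$, and it suffices to find $J$ for which $\gamma^J$ is homotopic to $\gamma^\Psi$.

\emph{Step 3: stretching.} A connected open set of area greater than $A$ contains a smoothly embedded closed square of area greater than $A$ around any given point. So by $(*)$ and the compactness of $M$, there are $\delta>0$ and finitely many embedded squares $[0,1]^2\to\Pi'$ of area greater than $A$ with the following property. For each $x$ there is a $\pi$--translate $Q$ of one of them such that $z_x\in[\delta,1-\delta]^2\subset Q$ and
\[ \Psi_x([-\delta,\delta]\times S^1\times Q)\subset\{|a_x|<R\}.\]
For $L>0$ give $\R\times S^1\times\Pi'$ the product complex structure defined by $\mathfrak j'_x$ and by the coordinate
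\[ w=La'_x+it'_x\in\CC/i\Z.\]
It is compatible with $\w'$. By a cutoff argument there is a family $J$ as in Step 2 for which $\Psi_x$ is holomorphic on the sets $[-\delta,\delta]\times S^1\times Q$ above. Let
\[ K=\Psi_x^{-1}(\Sigma_x^\circ)\cap\big((-\delta,\delta)\times S^1\times\operatorname{int}Q\big).\]
This is a properly embedded complex curve through $(0,0,z_x)$.

\begin{claim}\label{cl:graph}
If $L$ is large, then for all $x$ the curve $K$ contains the graph of a holomorphic map $h_x:\{|\re w|<L\delta/2\}\to\Pi'$ with $h_x(0)=z_x$.
\end{claim}

\begin{proof}
The forms $da'_x\wedge dt'_x$ and $\sigma'$ are non--negative on $K$, and each has integral at most $A$. Let $z:K\to Q$ be the projection. Let $l(r)$ be the length of the image under $z$ of $K\cap\{\re w=r\}$, counted with multiplicity, in the metric given by $\sigma'$ and $\mathfrak j'_x$. The coarea formula and the Cauchy--Schwarz inequality give
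\[ \int_{-L\delta}^{L\delta}l(r)\,dr\leq\Big(\int_K\sigma'\Big)^{1/2}\Big(\int_KL\,da'_x\wedge dt'_x\Big)^{1/2}\leq A\sqrt L.\]
So $\re w$ has regular values $r_-\in(-L\delta,-L\delta/2)$ and $r_+\in(L\delta/2,L\delta)$ with $l(r_\pm)\leq3A/(\delta\sqrt L)$. The set $\Gamma=z(K\cap\{\re w=r_\pm\})$ is closed in $\operatorname{int}Q$. Its length in the coordinates of the square tends to $0$ as $L\to\infty$, uniformly in $x$.

Let $O$ be the union of all horizontal and vertical segments running across $\operatorname{int}Q$ which miss $\Gamma$. Both coordinate projections of $\Gamma$ have small measure. So for large $L$ the set $O$ is connected, has area greater than $A$, and contains the boundary of a closed rectangle $D$ with $z_x\in\operatorname{int}D$.

The holomorphic map $z:K\cap\{r_-<\re w<r_+\}\to\operatorname{int}Q$ is proper over the complement of $\Gamma$. Its degree is therefore constant over $O$. This degree is $0$, since $\int_K\sigma'\leq A$. Hence $K\cap\{r_-\leq\re w\leq r_+\}$ has no points over $\partial D$. Let $K'$ be the component of
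\[ K\cap\{r_-\leq\re w\leq r_+,\ z\in D\}\]
which contains $(0,0,z_x)$. It is a compact surface with boundary in $\{\re w=r_\pm\}$. The boundary is non--empty because $\w'$ is exact on $E$. So $w$ exhibits $K'$ as a branched cover of the annulus $\{r_-\leq\re w\leq r_+\}$.

Each boundary circle of $K'$ has positive degree, so it is essential in $E$. Under $\Psi_x$ it becomes an essential embedded circle in the cylinder $\Sigma_x^\circ$. It therefore generates $\pi_1(\Sigma_x^\circ)=\pi_1(E)$ and has degree $1$. A compact connected subsurface of a cylinder, all of whose boundary circles are essential, has exactly two boundary circles. So the branched cover has degree $1$, and $K'$ is a graph.
\end{proof}

\emph{Step 4: comparison of the circle fields.} Put $\gamma'(x,\tau)=\Psi_x(0,\tau,h_x(i\tau))$. This loop is the component through $\Psi_x(x)$ of $\Sigma_x^\circ\cap\Psi_x(\{a'_x=0\})$, and the intersection is transverse along it. So it is independent of $Q$, depends smoothly and equivariantly on $x$, and defines a circle field.

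The bundle $E\times_\pi\Pi'\to M$ has contractible fibers, so it contracts fiberwise to the section $z_x$. Applying this contraction to $h_x$ deforms $\gamma'$ to $\gamma^\Psi$. The loops remain injective, since their $t'_x$--coordinate before applying $\Psi_x$ is $\tau$.

On the other hand, $g_x(w)=c_x^{-1}(\Psi_x(w,h_x(w)))$ is a holomorphic embedding of $\{|\re w|<L\delta/2\}$ into $\CC/i\Z$ which fixes $0$ and induces the identity on $\pi_1$. The only such embedding of the whole cylinder is the identity. By the compactness of normalized univalent maps, $g_x$ is $C^1$--close to the identity on $\{\re w=0\}$ for large $L$, uniformly in $x$. Linear interpolation between $g_x(i\tau)$ and $i\tau$, composed with $c_x$, deforms $\gamma'$ to $\gamma^J$ through circle fields. Thus $\gamma^\Psi$ is homotopic to $\gamma^J$ and is trivial. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:cone}}\label{sec:cone}

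For the manifolds which are not aspherical we quote the following result.

\begin{theorem}[Lin--Wu, Lalonde--McDuff]\label{thm:ruled}
On an orientable $S^2$--bundle over $T^2$, every class which contains a symplectic form contains infinitely many pairwise non--homotopic symplectic forms. Any two cohomologous symplectic forms are diffeomorphic.
\end{theorem}

The first statement is the main theorem of \cite{LW25} together with the remark which follows it. The second is proved in \cite{LM96}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem~1.1]{FV12} the class $\psi$ contains an invariant symplectic form $\w_0$, and $N$ fibers over $S^1$. If the fiber has positive genus, then $M$ is aspherical. Choose a tube and an element $f\neq1$ of $\GG$, and put $\w_i=(f^i)^*\w_0$. Theorem \ref{thm:group} gives all the assertions.

If the fiber is a sphere, then $e\cup p_*(\psi)=0$ forces $M=S^2\times T^2$. Cohomologous invariant symplectic forms are isotopic \cite{HW06}. So the homotopy class of an invariant form is a locally constant function of its cohomology class. The classes in question form the complement of the two axes in $H^2(M)=\R^2$. Hence only finitely many homotopy classes contain invariant forms, and we discard these from the infinitely many given by Theorem \ref{thm:ruled}.
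\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We may assume that the action is effective. Obviously (3) implies (1), and (1) implies (2) by \cite[Theorem~1]{Bow14}. Assume (2). If $M$ is aspherical, then (3) follows from Theorem \ref{thm:group}.

Otherwise the finite cover with a free action which we used in the proof of Theorem \ref{thm:group} is $S^2\times T^2$. Contracting a rational invariant symplectic form with $\partial_t$ gives an invariant fibration $M\to S^1$ with connected fiber $Y$. The orientable $3$--manifold $Y$ is finitely covered by $S^1\times S^2$, so it is $S^1\times S^2$ or $\R P^3\#\R P^3$. The class of a free orbit is central and of infinite order in $\pi_1(Y)$, so $Y=S^1\times S^2$. The monodromy preserves this class and the orientation, and hence acts trivially on homology. By Gluck's theorem \cite{Glu62} it is isotopic to the identity or to the Gluck twist. Both preserve each sphere $\mathrm{pt}\times S^2$. So $M$ is an $S^2$--bundle over $T^2$, and Theorem \ref{thm:ruled} gives (3).
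\end{proof}

Our method does not apply to actions with fixed points, for which a symplectic $M$ is rational or ruled (see \cite{Bow14}). Also, every form constructed here is diffeomorphic to an invariant one. The following weaker version of the question raised in \cite{FV12} is therefore not decided by our results.

\begin{question}
Let $M$ be a closed $4$--manifold with a free circle action. Is every symplectic form on $M$ the pullback of an invariant form by a diffeomorphism?
\end{question}

\end{document}
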